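\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\NS{\operatorname{NS}}
\def\Ker{\operatorname{Ker}}
\def\im{\operatorname{Im}}
\def\Tors{\operatorname{Tors}}
\def\spe{\operatorname{sp}}

\title{Failure of the integral Hodge conjecture for products of simply connected surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

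\begin{document}

\begin{abstract}
A homotopy $K3$ surface is a complex surface homotopy equivalent to a $K3$ surface. We show that the integral Hodge conjecture can fail for the product of a $K3$ surface and a projective homotopy $K3$ surface, and hence for a fourfold diffeomorphic to a product of two $K3$ surfaces. More precisely, for every $m\ge 2$ we find an elliptic $K3$ surface $J$ and a simply connected elliptic surface $S$ such that the group of integral Hodge classes of degree $4$ on $J\times S$ modulo algebraic classes is $\Z/m\Z$. For a very general elliptic surface with a section and $p_g=q=1$, times its associated $K3$ surface, this group is $\Z/6\Z$. For surfaces with $K^2=p_g=1$ it surjects onto $\Z/6\Z$. The obstruction comes from degenerations whose vanishing cycles do not form a primitive sublattice.
\end{abstract}

\maketitle

\section*{Introduction}

The \textsl{defect} $Z^4(X)$ of a smooth complex projective variety $X$ is the group of integral Hodge classes of degree $4$ on $X$ modulo the classes of algebraic cycles. The first examples with $Z^4(X)\neq 0$ are due to Atiyah--Hirzebruch \cite{AH} and Koll\'ar \cite{Kol}. More recently, Benoist and Ottem \cite{BO} showed that the defect is nonzero for the product of an Enriques surface and a very general curve of positive genus (see also \cite{CT}), and Engel, de Gaay Fortman and Schreieder \cite{EGS} disproved the integral Hodge conjecture for abelian varieties. Alexandrou \cite{Al} has used bielliptic surfaces to obstruct universal zero-cycles and to produce non-algebraic classes of infinite order. To our knowledge, all previous counterexamples on products of curves and surfaces involve a factor with nontrivial fundamental group. The case of two simply connected surfaces was open.

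In this case the question is whether every morphism of integral Hodge structures $H^2(X)\to H^2(Y)$ is induced by an integral cycle. Surfaces with $p_g=1$ provide the basic test. By Morrison \cite{Mo}, such a surface $Y$ has an \textsl{associated $K3$ surface} $K$, which comes with a Hodge isometry $\phi\colon T(K)\to T(Y)$ of transcendental lattices. If $Y$ is itself a $K3$ surface, then $\phi$ is induced by an integral cycle, by work of Mukai and Orlov \cite{Mu}, \cite{Or}. If $Y$ is an elliptic surface with a section and $p_g=q=1$, Alexeev and Zhang \cite{AZ} have constructed a cycle inducing $6\phi$.

We prove that such denominators cannot be avoided, even for simply connected $Y$. The argument has four steps.
\begin{enumerate}
\item Find a semistable degeneration of $Y$ to a surface $V_1\cup V_2$ for which $H_1(V_1)$ has torsion. The vanishing cycles then have finite index greater than one in their saturation $W$.
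\item Show that a cycle inducing $k\phi$ on a very general fiber spreads out, after a base change, together with the $K3$ surface.
\item Show that on a Kulikov model of the resulting family of $K3$ surfaces the vanishing cycles are saturated.
\item Show that an algebraic correspondence takes vanishing cycles to vanishing cycles. Thus $kW$ consists of vanishing cycles, and $k$ annihilates the torsion of $H_1(V_1)$.
\end{enumerate}
Steps (2), (3) and (4) do not depend on the particular surface $Y$. We carry out Step (1) in three cases.

In the first, $Y=S$ is an elliptic surface over $\PP^1$ with one multiple fiber, of multiplicity $m$, whose Jacobian $J$ is a $K3$ surface. We construct such surfaces with
$$Z^4(J\times S)\cong \Z/m\Z$$
for every $m\ge2$ (Theorem~\ref{main}). So the defect of a product of two simply connected surfaces can be any finite cyclic group. For odd $m$, the surface $S$ is one of Kodaira's homotopy $K3$ surfaces \cite{Kod}, and $J\times S$ is diffeomorphic to $J\times J$.

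In the second, $Y$ is a very general elliptic surface with a section and $p_g=q=1$. Here $V_1$ is bielliptic, and $Z^4(K\times Y)\cong\Z/6\Z$ (Theorem~\ref{ee}). Thus the multiplier $6$ in \cite{AZ} is the best possible. In the third, $Y$ is a very general surface of general type with $K_Y^2=p_g=1$, and $Z^4(K\times Y)$ surjects onto $\Z/6\Z$ (Theorem~\ref{kynev}). In this last case we do not determine the group.

Section 1 fixes notation and states the results we quote. Section 2 treats vanishing cycles with integer coefficients, and Section 3 derives the obstruction. The elliptic surfaces with a multiple fiber are constructed in Section 4, and the other two families are dealt with in Section 5.

\section{Preliminaries}

\subsection{Transcendental lattices and the defect}
Homology and cohomology have integer coefficients unless otherwise stated. We say that a smooth projective surface $Y$ is \textsl{of $K3$ type} if $p_g(Y)=1$ and $H^2(Y)$ is torsion free. We identify $H^2(Y)$ with $H_2(Y)$ and put $T(Y)=\NS(Y)^\perp$. Since $p_g=1$, the Hodge structure $T(Y)_\Q$ is irreducible. If $K$ is a projective $K3$ surface, a two-dimensional cycle $Z$ on $K\times Y$ induces a map $Z_*\colon H_2(K)\to H_2(Y)$, which takes $T(K)$ to $T(Y)$.

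\begin{definition}
Let $Y$ be of $K3$ type. Then $I(Y)$ is the set of integers $k>0$ for which there exist a projective $K3$ surface $K$, a Hodge isometry $\phi\colon T(K)\to T(Y)$, and an integral cycle $Z$ on $K\times Y$ with $Z_*|T(K)=k\phi$. We say that $Y$ \textsl{satisfies} (G) if $T(Y)$ is unimodular and its only Hodge endomorphisms are the integers.
\end{definition}

\begin{lemma}\label{cyclic}
Suppose that $Y$ satisfies {\rm(G)} and that $\phi\colon T(K)\to T(Y)$ is a Hodge isometry. Then $Z^4(K\times Y)$ is cyclic, generated by the class $[\phi]\in T(K)\otimes T(Y)$. Moreover, $k[\phi]$ is algebraic if and only if $Z_*|T(K)=k\phi$ for some cycle $Z$.
\end{lemma}
\begin{proof}
By unimodularity, $H^2=\NS\oplus T$ for both surfaces. By the K\"unneth formula, the group of Hodge classes in $H^4(K\times Y)$ is therefore
$$H^4(K)\oplus H^4(Y)\oplus\big(\NS(K)\otimes \NS(Y)\big)\oplus \Z[\phi].$$
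The first three summands are algebraic and act as zero on $T(K)$.
\end{proof}

\subsection{Elliptic surfaces}
The following facts can be found in \cite[Chapters I and II]{FM}.

\begin{theorem}\label{elliptic}
Let $V\to C$ be a relatively minimal elliptic surface with Euler number $e>0$, general fiber $F$, and multiple fibers $m_iF_i$. Then $\chi(\cO_V)=e/12$, and $\pi_1(V)$ is the orbifold fundamental group of $C$ with orbifold points of orders $m_i$. If $C=\PP^1$, then $K_V=(e/12-2)F+\sum_i(m_i-1)F_i$. If $V$ is rational with a section and $12$ nodal fibers, its monodromy group is $SL_2(\Z)$. \qed
\end{theorem}

\subsection{Three families of surfaces of $K3$ type}\label{families}
Let $II_{2,n}$ be the even unimodular lattice of signature $(2,n)$. Each of the following families is parametrized by an irreducible variety.
\begin{enumerate}
\item[(i)] Smooth Weierstrass $K3$ surfaces. Their period map dominates the period space of $II_{2,18}$.
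\item[(ii)] \textsl{Elliptic-elliptic surfaces} $y^2=x^3+Ax+B$. Here $(E,o)$ is an elliptic curve, $A\in H^0(\cO_E(4o))$, $B\in H^0(\cO_E(6o))$, and we assume that the discriminant has simple zeros. They have $p_g=q=1$ and $\pi_1\cong\Z^2$. By Engel--Greer--Ward \cite{EGW}, their period map dominates the period space of $II_{2,10}$.
\item[(iii)] Smooth complete intersections of type $(6,6)$ in $\PP(1,2,2,3,3)$. These are the general minimal surfaces with $K^2=p_g=1$. By Catanese and Todorov \cite{Ca}, \cite{To}, they are simply connected and their period map dominates the period space of $II_{2,18}$.
\end{enumerate}
A nonzero Hodge class in $II_{2,n}$, or a non-scalar Hodge endomorphism, confines the period point to a finite union of proper linear subspaces. Hence a very general member of each family has transcendental lattice $II_{2,n}$ and satisfies (G). It has an associated $K3$ surface, by the surjectivity of the period map for $K3$ surfaces.

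\begin{theorem}[{\cite[Theorem 1.3]{AZ}}]\label{AZthm}
Let $Y$ be a very general elliptic-elliptic surface, with associated $K3$ surface $K$ and Hodge isometry $\phi$. There is an integral cycle $Z$ on $K\times Y$ with $Z_*|T(K)=6\phi$. \qed
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.3]{FPR}}]\label{FPRthm}
A Gorenstein stable surface with $K^2=p_g=1$ and $q=0$ is a complete intersection of type $(6,6)$ contained in the smooth locus of $\PP(1,2,2,3,3)$. \qed
\end{theorem}

\subsection{Degenerations}
A \textsl{degeneration} is a proper holomorphic map $\cX\to\Delta$ from a three-dimensional complex manifold onto a disk, which is smooth over $\Delta^*$. For $t\ne0$, inclusion defines the specialization map
$$\spe\colon H_2(X_t)\to H_2(\cX)\cong H_2(X_0).$$
The elements of its kernel are the \textsl{vanishing cycles}. Let $N$ be the logarithm of a unipotent power of the monodromy on $H_2(X_t;\Q)$. When $H_2(X_t)$ is torsion free, put
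$$W=H_2(X_t)\cap\im N.$$
The lattice $W$ depends only on the family over $\Delta^*$ and is unchanged by base change. Since $\spe$ is invariant under monodromy, $\spe(W)$ is a torsion group.

\begin{theorem}[Kulikov, Persson--Pinkham \cite{Ku}, \cite{PP}]\label{kulikov}
Let $\cK\to\Delta$ be a flat projective family whose fibers over $\Delta^*$ are smooth $K3$ surfaces, and suppose that $N^2=0$. After a base change, there is a bimeromorphic map from $\cK$ to a degeneration $\cX$, an isomorphism over $\Delta^*$, such that one of the following holds.
\begin{enumerate}
\item[\rm(i)] $X_0$ is smooth.
\item[\rm(ii)] $X_0=V_0\cup\dots\cup V_r$ is a reduced normal crossing chain, whose double curves $D_i=V_{i-1}\cap V_i$ are smooth elliptic curves. The surfaces $V_0$ and $V_r$ are rational. For $0<i<r$, the surface $V_i$ is a possibly blown up elliptic ruled surface with sections $D_i$ and $D_{i+1}$. On every component, the double locus is anticanonical. \qed
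\end{enumerate}
\end{theorem}

\section{Vanishing cycles with integer coefficients}

\subsection{The action of a correspondence}
For a proper map $p$ of complex manifolds of the same dimension, $p^!$ denotes the pullback on homology, defined by Poincar\'e duality from the pullback on cohomology with compact supports.

\begin{lemma}\label{corr}
Let $\cX\to\Delta'$, $\cZ\to\Delta'$ and $\cY\to\Delta$ be degenerations. Let $p\colon\cZ\to\cX$ be a holomorphic map over $\Delta'$, and let $q\colon\cZ\to\cY$ be a holomorphic map covering $s\mapsto t=s^e$. Then, for $s\neq0$, the map $(q_s)_*p_s^!\colon H_2(X_s)\to H_2(Y_t)$ takes vanishing cycles to vanishing cycles.
\end{lemma}
\begin{proof}
The map $p$ is proper, so it defines $p^!\colon H_2(\cX)=H^4_c(\cX)\to H^4_c(\cZ)=H_2(\cZ)$. Let $U\subseteq\Delta'-\{0\}$ be a small disk around $s$, and let $\theta$ be the positive generator of $H^2_c(U)$. Under Poincar\'e duality, $\spe$ is obtained by extending a class in $H^2(X_s)$ over the preimage of $U$ and taking its product with the pullback of $\theta$. The same description holds for $\cZ$, so $p^!\circ\spe=\spe\circ\, p_s^!$. Hence
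$$\spe\circ\,(q_s)_*p_s^!=q_*p^!\circ\spe,$$
which proves the lemma.
\end{proof}

\subsection{Degenerations with two components}

\begin{definition}
A \textsl{two-component degeneration} is a projective degeneration $\cY\to\Delta$ whose smooth fibers are of $K3$ type, and whose central fiber is the reduced union of two smooth surfaces $V_1$, $V_2$ meeting transversally along a smooth connected curve $D$.
\end{definition}

As there are no triple points, such a degeneration has $N^2=0$.

\begin{lemma}\label{two}
For a two-component degeneration, $\spe(W)=\Tors H_2(Y_0)$. This group contains a subgroup isomorphic to $\Tors H_1(V_1)$.
\end{lemma}
\begin{proof}
By the local invariant cycle theorem \cite{Cl}, the image of $H^2(Y_0;\Q)$ in $H^2(Y_t;\Q)$ is $\Ker N$. Dually, the kernel of $\spe\otimes\Q$ is $\im N$. Thus $W$ is the preimage of $\Tors H_2(Y_0)$, and the first statement will follow if the cokernel of $\spe$ is torsion free.

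The map $\spe$ is induced by the Clemens map $c\colon Y_t\to Y_0$. This map is a homeomorphism over $Y_0-D$ and an oriented circle bundle over $D$. By excision, the mapping cone of $c$ has the homology of the Thom space of the associated disk bundle over $D$. So the cokernel of $\spe$ embeds in $H_0(D)=\Z$.

For the second statement, the Mayer--Vietoris sequence shows that the kernel of $H_2(V_1)\oplus H_2(V_2)\to H_2(Y_0)$ is generated by $([D],-[D])$. This class has infinite order because $V_1$ is projective. Therefore $\Tors H_2(V_1)$ injects into $H_2(Y_0)$. Finally, $\Tors H_2(V_1)\cong\Tors H^2(V_1)\cong\Tors H_1(V_1)$.
\end{proof}

\begin{remark}
A case of this phenomenon appears in the work of Friedman and Griffiths \cite[\S3]{FG} on surfaces with $K^2=1$ and $p_g=2$. They show that, in the presence of an Enriques component, the classes coming from the double curves have index $2$ in the weight one lattice. The related question of an invariant cycle theorem over $\Z$ is studied by Arapura, Greer and Zhang \cite{AGZ}.
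\end{remark}

\subsection{The $K3$ case}
The next lemma is essentially known (compare \cite[\S3]{Fr}). We include a proof, since we need it for every Kulikov model.

\begin{lemma}\label{k3}
If $\cX$ is as in Theorem~\ref{kulikov}, then $H_2(X_0)$ is torsion free. Hence every element of $W$ is a vanishing cycle.
\end{lemma}
\begin{proof}
We may assume that we are in Case (ii). There is an exact sequence
$$\bigoplus_iH_2(D_i)\xrightarrow{\ \delta\ }\bigoplus_iH_2(V_i)\to H_2(X_0)\to\bigoplus_iH_1(D_i),$$
in which every term except possibly $H_2(X_0)$ is free. So it suffices to show that $\delta$ is injective modulo every prime $\ell$.

Suppose that $\delta(\sum a_i[D_i])\equiv0 \bmod \ell$. Then $a_i[D_i]-a_{i+1}[D_{i+1}]\equiv0$ in $H_2(V_i)$, where the terms $D_0$ and $D_{r+1}$ are omitted. Intersecting with a ruling gives $a_i\equiv a_{i+1}$ for $0<i<r$.

The triple point formula $(D_i^2)_{V_{i-1}}+(D_i^2)_{V_i}=0$ gives $\sum_iK_{V_i}^2=0$. A minimal rational surface has $K^2\ge8$, and a minimal elliptic ruled surface has $K^2=0$. Hence some $V_i$ contains a $(-1)$-curve. This curve has intersection number $1$ with one double curve of $V_i$, and $0$ with the other if there is one. Thus one of the $a_j$ is zero modulo $\ell$, and so they all are.
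\end{proof}

\section{The obstruction}

\subsection{Cycles in families}
Let $\cY\to Q$ be a smooth projective family of surfaces of $K3$ type over a connected complex manifold. The transcendental lattices of the very general fibers form a primitive local subsystem $\TT_\cY$ of the second cohomology. We have $T(Y_q)\subseteq(\TT_\cY)_q$, with equality exactly where the Picard number is minimal. The monodromy on $\TT_\cY^\perp$ is finite, because it fixes an ample class in a lattice of signature $(1,*)$.

\begin{lemma}\label{propagate}
Let $\cK\to Q$ be a smooth projective family of $K3$ surfaces, and let $Z_q$ be a family of cycles on $K_q\times Y_q$ with locally constant class. Suppose that the Picard number of $Y_q$ is minimal at $q_0$, and that $(Z_{q_0})_*|T(K_{q_0})$ is $k$ times a Hodge isometry onto $T(Y_{q_0})$, where $k>0$. Then $\frac1kZ_*$ is an isometry of local systems $\TT_\cK\to\TT_\cY$. In particular, $k\in I(Y_q)$ for every $q\in Q$.
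\end{lemma}
\begin{proof}
Looking at a very general point, we see that $Z_*$ maps $\TT_\cK$ to $\TT_\cY$. It is nonzero at $q_0$. By irreducibility at a very general point, it is an isomorphism over $\Q$. So $\TT_\cK$ has the same rank as $T(Y_{q_0})$, and hence as $T(K_{q_0})$. It follows that $(\TT_\cK)_{q_0}=T(K_{q_0})$. Thus $\frac1kZ_*$ is an isometry at $q_0$, and therefore everywhere. At each point it is a morphism of Hodge structures, so it restricts to an isometry of transcendental lattices.
\end{proof}

Now let $\cY\subseteq\PP^n\times P$ be a flat projective family, where $P$ is an irreducible variety or a disk. Consider triples $(p,K,Z)$, where $Y_p$ is smooth, $K$ is a $K3$ surface in some projective space, and $Z$ is the difference of the cycles of two subschemes of $K\times Y_p$. Relative Hilbert schemes give countably many irreducible spaces $H$, projective over $P$, which carry flat families of such data. Each $H$ has a dense Zariski open subset $H^\circ$ over which $Y_p$ is smooth and $K$ is a smooth $K3$ surface, and every triple occurs in some $H^\circ$. For a disk, these spaces are the components of the pullbacks of the corresponding spaces over the Hilbert scheme of $\PP^n$.

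Call $p\in P$ \textsl{generic} if $Y_p$ is smooth of minimal Picard number and every $H$ whose image contains $p$ surjects onto $P$. A very general point is generic.

\subsection{The divisibility theorem}

\begin{theorem}\label{obstruction}
Let $\cY\to\Delta$ be a two-component degeneration over a sufficiently small disk. For all but countably many $t\in\Delta^*$, every $k\in I(Y_t)$ annihilates $\Tors H_1(V_1)$.
\end{theorem}
\begin{proof}
Let $t_0$ be generic and let $k\in I(Y_{t_0})$. The corresponding triple is a point $h_0\in H^\circ$, for some $H$ which surjects onto $\Delta$. Cutting by general hyperplanes through $h_0$ gives an irreducible curve in $H$ which contains $h_0$ and is finite over $\Delta$. Let $C$ be its normalization, and let $Q\subseteq C$ be the preimage of $H^\circ$. The complement of $Q$ is discrete, so $Q$ is connected. By Lemma~\ref{propagate}, $\phi=\frac1kZ_*$ is an isometry $\TT_\cK\to\TT_\cY$ over $Q$.

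Choose a small disk $\Delta'\subseteq C$ centered at a point over $0$, with a coordinate $s$ such that $t=s^e$. Over $\Delta'$ we have a flat projective family $\cK$, whose fibers for $s\ne0$ are smooth $K3$ surfaces. For both $\cK$ and $\cY$, the operator $N$ vanishes on $\TT^\perp$, so that $W\subseteq\TT$. As $\phi$ commutes with monodromy, the family $\cK$ has $N^2=0$, and
$$\phi(W_\cK)=W_\cY.$$

After a further base change, replace $\cK$ by a model $\cX$ as in Theorem~\ref{kulikov}. The family of cycles is an integral combination of irreducible threefolds dominating $\Delta'$. Each of these has a resolution which maps holomorphically to both $\cX$ and $\cY$, and which is a degeneration after shrinking $\Delta'$. By Lemma~\ref{corr}, $(Z_s)_*$ takes vanishing cycles of $\cX$ to vanishing cycles of $\cY$. By Lemma~\ref{k3}, $W_\cK$ consists of vanishing cycles. Hence so does $(Z_s)_*W_\cK=kW_\cY$. Thus $k$ annihilates $\spe(W_\cY)$, and Lemma~\ref{two} completes the proof.
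\end{proof}

\begin{corollary}\label{global}
Let $\cY\to P$ be a smooth projective family of surfaces of $K3$ type over an irreducible variety, and let $\ell>0$. Suppose that every dense Zariski open $U\subseteq P$ admits a map $\Delta^*\to U$ along which the family extends to a two-component degeneration, with an element of order $\ell$ in $H_1(V_1)$. Then $I(Y_p)\subseteq\ell\Z$ for very general $p\in P$.
\end{corollary}
\begin{proof}
Let $p$ be generic, let $k\in I(Y_p)$, and choose $H^\circ$ containing a corresponding triple. Applying Lemma~\ref{propagate} to a resolution of $H^\circ$, we get $k\in I(Y_{p'})$ for every $p'$ in the image of $H^\circ$. This image contains a dense Zariski open set, so $\ell\mid k$ by Theorem~\ref{obstruction}.
\end{proof}

\section{Elliptic surfaces with one multiple fiber}

\subsection{Construction of the degeneration}
Fix $m\ge2$. Let $u,v$ be affine coordinates on the two factors of $\PP^1\times\PP^1$, and let
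$$\cC\subseteq\PP^1\times\PP^1\times\Delta$$
be the closure of $\{uv=t^m\}$. For $t\ne0$ the fiber $C_t$ is a smooth rational curve. The central fiber is the union of $\Gamma_1=\{v=0\}$ and $\Gamma_2=\{u=0\}$. These meet at the origin $o$, which is the only singular point of $\cC$. The section $\Sigma=\{u=1\}$ meets $\Gamma_1$ at a point $b$.

Choose very general forms $A$ and $B$ of bidegrees $(4,4)$ and $(6,6)$, and let $\cJ\to\cC$ be the Weierstrass fibration $y^2=x^3+Ax+B$. Over each $\Gamma_i$ it is a rational elliptic surface with $12$ nodal fibers, and the fibers over $o$ and $b$ are smooth. For small $t\neq0$, the surface $J_t$ is a smooth $K3$ surface with $24$ nodal fibers. The restrictions of $A$ and $B$ to a given smooth $C_t$ can be any forms of degrees $8$ and $12$. So, by \S\ref{families}, for all but countably many $t$ the surface $J_t$ satisfies (G), with $T(J_t)\cong II_{2,18}$.

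Let $\cG$ be the sheaf on $\cC$ of sections of the fiberwise smooth locus of $\cJ$ which are killed by $m$. It acts on $\cJ$ by translations. Away from the discriminant, it is the local system with fiber $H_1(F;\Z/m\Z)$, where $F$ is the elliptic fiber. Put $\cC^\circ=\cC-(\Sigma\cup\{o\})$.

\begin{proposition}\label{construct}
After shrinking $\Delta$, there is a two-component degeneration $\cY\to\cC\to\Delta$ with the following properties.
\begin{enumerate}
\item[\rm(i)] Over $\cC^\circ$, it is the twist of $\cJ$ by a $\cG$-torsor.
\item[\rm(ii)] For $t\ne0$, the surface $Y_t$ is a simply connected elliptic surface over $C_t$, with $24$ nodal fibers and one multiple fiber, of multiplicity $m$.
\item[\rm(iii)] $H_1(V_1)\cong\Z/m\Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first give local models near $\Sigma$ and $o$. Write a small neighborhood of $\Sigma$ as a quotient by $\mu_m$ by setting $u-1=w^m$. Do the same for a small neighborhood of $o$ by setting
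$$u=\tilde u^{m},\qquad v=\tilde v^{m},\qquad t=\tilde u\tilde v,\qquad \zeta\cdot(\tilde u,\tilde v)=(\zeta\tilde u,\zeta^{-1}\tilde v).$$
Let $U=\widetilde U/\mu_m$ be the disjoint union of these two neighborhoods. We take them to be defined by small bounds on $|w|$ and on $|\tilde u|,|\tilde v|$. Then they are contractible, and remain so when $\Delta$ is shrunk. We may assume that $\cJ\to\cC$ is smooth over $U$, so that $\cG$ is constant on each component of $U$.

On each component, choose an injective homomorphism from $\mu_m$ to the group of sections of $\cG$. Let $\mu_m$ act on $\cJ\times_U\widetilde U$ by the resulting translations on the first factor and by the covering action on the second. This action is free, so
$$\cY_U=(\cJ\times_U\widetilde U)/\mu_m$$
is a complex manifold. Over $U^\circ=U\cap\cC^\circ$ it is the twist of $\cJ$ by a class $\xi\in H^1(U^\circ;\cG)$.

Next we extend $\xi$ to $\cC^\circ$. Since $H^1(U;\cG)=0$, the Mayer--Vietoris sequence gives an exact sequence
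$$H^1(\cC^\circ;\cG)\to H^1(U^\circ;\cG)\to H^2(\cC;\cG).$$
As $\Delta$ shrinks, the direct limit of the last group is $H^2(C_0;\cG)$, by proper base change. This group is unchanged if we remove finitely many points from $C_0$ and take compact supports. By Poincar\'e duality, it is therefore the sum over $i=1,2$ of the coinvariants of the monodromy of $\Gamma_i$ on $H_1(F;\Z/m\Z)$. These coinvariants vanish, because both monodromy groups are $SL_2(\Z)$. So $\xi$ extends after shrinking $\Delta$. Twist $\cJ|\cC^\circ$ by an extension and glue in $\cY_U$. This defines $\cY$, which is proper over $\cC$ and satisfies (i).

The map $\cY\to\Delta$ is smooth away from the fiber over $o$, where it has the local form $t=\tilde u\tilde v$. Thus $Y_0=V_1\cup V_2$ is reduced with normal crossings. Here $V_i$ is a smooth elliptic surface over $\Gamma_i$, and the double curve is the reduced fiber over $o$. The surface $V_1$ has $12$ nodal fibers and two fibers of multiplicity $m$, over $o$ and $b$. For $t\ne0$, the surface $Y_t$ has $24$ nodal fibers and one fiber of multiplicity $m$. By Theorem~\ref{elliptic}, $\pi_1(V_1)\cong\Z/m\Z$, while $Y_t$ is simply connected with $p_g=1$.

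It remains to prove projectivity. The closure in $\cJ$ of the $m$-torsion points of the smooth fibers is a divisor which is finite and surjective over $\cC$. It is invariant under $\cG$, so it defines a divisor $M$ on the manifold $\cY$. All fibers of $\cY\to\cC$ are irreducible, so $M$ is ample relative to $\cC$. Adding the pullback of a large multiple of $\cO(1,1)$ gives a divisor which is ample on $Y_0$, and hence relatively ample over a smaller disk.
\end{proof}

\subsection{The Hodge isometry}
Fix $t\ne0$ such that $J=J_t$ satisfies (G), and write $S=Y_t$. Let $F=mF_0$ be the class of a fiber of $S$, where $F_0$ is the reduced multiple fiber. Multiplication by $m$ on $\cJ$ is invariant under translation by $\cG$. It therefore defines a meromorphic, hence rational, map
$$\pi\colon S\dashrightarrow J$$
of degree $m^2$. The use of such a map to compare an elliptic surface with its Jacobian is classical; see \cite{BKL}.

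\begin{proposition}\label{isometry}
The map $\phi=\frac1m\pi^*$ is a Hodge isometry from $T(J)$ onto $T(S)$.
\end{proposition}
\begin{proof}
The map $\pi^*\colon T(J)\to T(S)$ multiplies the intersection form by $m^2$. By irreducibility it is an isomorphism over $\Q$. Since $T(J)$ is unimodular, it is enough to show that $\pi^*x$ is divisible by $m$ for all $x\in T(J)$. By Poincar\'e duality, we must check that
$$\langle\pi^*x,y\rangle\equiv0\pmod m\qquad\text{for all } y\in H_2(S).$$

First, there is a divisor $G$ on $S$ with $G\cdot F_0=1$. Indeed, on the geometric generic fiber of $S\to C_t$, any two points of $\pi^{-1}(0)$ differ by an $m$-torsion class. So the divisor class $mp$, for $p\in\pi^{-1}(0)$, is independent of $p$ and is Galois invariant. The Brauer group of $\C(C_t)$ vanishes by Tsen's theorem, so this class contains a divisor defined over $\C(C_t)$. Its closure $G$ has $G\cdot F=m$. Since $\pi^*x$ is orthogonal to $G$, we may subtract a multiple of $[G]$ from $y$ and assume that $y\cdot F_0=0$.

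Let $C^*\subseteq C_t$ be the complement of the $25$ points under the singular and multiple fibers, and let $S^*$ and $J^*$ be its preimages. The map $H_2(S)\to H_2(S,S^*)\cong\Z^{25}$ is given by intersection with the reduced fibers over these points, which are irreducible. Hence $y$ comes from $H_2(S^*)$.

The fibration $S^*\to C^*$ is a torsor under $J^*$. So the two fibrations have the same local system $\mathcal H$ of first homology groups, and $\pi$ acts on $\mathcal H$ as multiplication by $m$. As $C^*$ has the homotopy type of a graph, the Leray spectral sequence identifies both $H_2(S^*)$ and $H_2(J^*)$, modulo the class of a fiber, with $H_1(C^*;\mathcal H)$. It follows that $\pi_*y$ lies in $mH_2(J)$, up to a multiple of the class of a fiber. Therefore $\langle\pi^*x,y\rangle=\langle x,\pi_*y\rangle$ is divisible by $m$.
\end{proof}

\subsection{The defect of $J\times S$}

\begin{theorem}\label{main}
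For every $m\ge2$, there exist a projective elliptic $K3$ surface $J$ and a simply connected projective elliptic surface $S$, with Jacobian $J$ and a single multiple fiber of multiplicity $m$, such that
$$Z^4(J\times S)\cong\Z/m\Z.$$
If $m$ is odd, then $S$ is a homotopy $K3$ surface and $J\times S$ is diffeomorphic to $J\times J$.
\end{theorem}
\begin{proof}
Take $J=J_t$ and $S=Y_t$ for a very general small $t$. By Proposition~\ref{isometry}, $S$ satisfies (G) and the graph of $\pi$ induces $m\phi$. By Lemma~\ref{cyclic}, $Z^4(J\times S)$ is cyclic of some order $k$ dividing $m$, and $k\in I(S)$. By Theorem~\ref{obstruction} and Proposition~\ref{construct}(iii), $m$ divides $k$.

If $m$ is odd, then $K_S=(m-1)F_0$ is divisible by $2$. So the intersection form of $S$ is even and unimodular of signature $(3,19)$. By Wall's theorem \cite{Wa}, $S$ is $h$-cobordant to $J$. The product of an $h$-cobordism with $J$ is a simply connected $h$-cobordism of dimension $9$, which is trivial by the $h$-cobordism theorem.
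\end{proof}

\begin{corollary}
There are simply connected projective surfaces $J$ and $S$ such that $H^2(J)$ and $H^2(S)$ are Hodge isometric, but no integral cycle induces an isomorphism between them. In particular, their integral Chow motives are not isomorphic.
\end{corollary}
\begin{proof}
Take $m\ge3$ odd. Both N\'eron--Severi lattices are even and unimodular of signature $(1,1)$, so $\phi$ extends to a Hodge isometry of $H^2$. By (G), every isomorphism of Hodge structures restricts to $\pm\phi$ on $T(J)$, and $[\phi]$ is not algebraic.
\end{proof}

\section{Two further families with $p_g=1$}

\subsection{Elliptic-elliptic surfaces}

\begin{theorem}\label{ee}
If $Y$ is a very general elliptic-elliptic surface and $K$ is its associated $K3$ surface, then $Z^4(K\times Y)\cong\Z/6\Z$.
\end{theorem}
\begin{proof}
By Lemma~\ref{cyclic} and Theorem~\ref{AZthm}, the group is cyclic of order dividing $6$. So it suffices to verify the hypothesis of Corollary~\ref{global} for $\ell=2$ and $\ell=3$.

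Given $U$, choose a general $(E,A,B)\in U$ and a point $q\in E$ of order $\ell$. We may assume that neither $A$ nor $4A^3+27B^2$ vanishes at $q$. Let $\sigma\in H^0(\cO_E(6o))$ have divisor $6q$, and set
$$A_t=t^4A,\qquad B_t=(1-t^6)\sigma+t^6B.$$
This algebraic curve lies in $U$ at $t=1$, and hence for all small $t\ne0$.

Let $\cC$ be the blowup of $E\times\Delta$ at $(q,0)$. Let $R$ be the exceptional curve and $\widetilde E$ the proper transform of $E\times\{0\}$. Let $L$ be the pullback of $\cO_E(o)$, twisted by $-R$. The sections $A_t$ and $B_t$ vanish to orders $4$ and $6$ at $(q,0)$, so they define sections of $L^4$ and $L^6$. Let $\cY\to\cC$ be the corresponding Weierstrass fibration.

Choose a local coordinate $z$ at $q$ with $\sigma=z^6$. In the homogeneous coordinates $(z:t)$ on $R$, the part $V_2$ of $\cY$ over $R$ is
$$y^2=x^3+A(q)t^4x+z^6+B(q)t^6.$$
By our assumptions at $q$, its discriminant has $12$ simple zeros, none of them at $R\cap\widetilde E$. Thus $V_2$ is smooth.

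The part $V_1$ over $\widetilde E$ is $y^2=x^3+\beta$, where $\beta$ is a nowhere vanishing section of $L^6|\widetilde E$. So $\cY\to\cC$ is smooth along $V_1$, and $\cY$ is a two-component degeneration.

The sixth roots of $\beta$ form a $\mu_6$-torsor, whose associated line bundle $L|\widetilde E=\cO_E(o-q)$ has order $\ell$. Hence $V_1\to E$ is a fiber bundle with a section, with fiber $\C/\Z[\omega]$ for $\omega=e^{2\pi i/3}$, and with monodromy group $\mu_\ell$. If $\zeta$ generates $\mu_\ell$, then
$$H_1(V_1)\cong H_1(E)\oplus\Z[\omega]/(1-\zeta).$$
The second summand is $(\Z/2\Z)^2$ for $\ell=2$ and $\Z/3\Z$ for $\ell=3$.
\end{proof}

\subsection{Surfaces with $K^2=p_g=1$}
Here the degenerations come from surfaces with a simple elliptic singularity. We begin with their resolutions.

\begin{lemma}\label{pairs}
For $\ell=2$ and for $\ell=3$, there exist a smooth projective surface $V$ and a smooth elliptic curve $D\subseteq V$ such that:
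\begin{enumerate}
\item[\rm(i)] $p_g(V)=q(V)=0$ and $H_1(V)\cong\Z/\ell\Z$;
\item[\rm(ii)] $D^2\in\{-1,-2\}$ and $(K_V+D)^2=1$;
\item[\rm(iii)] $K_V+D$ has positive degree on every irreducible curve other than $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell=2$. On a general Enriques surface with an ample class $L$ of square $2$, there is an irreducible curve in $|L|$ with exactly one node. This is a special case of the main theorem of \cite{CDGK}, which applies to all polarizations that are not numerically divisible by $2$. Let $V$ be the blowup at the node, with exceptional curve $e$, and let $D\equiv L-2e$ be the proper transform. Then $D^2=-2$ and
$$K_V+D\equiv L-e\equiv\tfrac12(L+D).$$
Properties (i)--(iii) follow.

Let $\ell=3$. For a general quadratic polynomial $h(\lambda)$, consider the rational elliptic surface
$$y^2+\lambda xy+\lambda h(\lambda)y=x^3.$$
Its discriminant is $\lambda^4h^3(\lambda^2-27h)$. It has a fiber of type $IV$ at $\lambda=0$, two fibers of type $I_3$, and two nodal fibers. The section $P=(0,0)$ has order $3$, and the sections $O,P,2P$ meet the three components of each $I_3$ fiber.

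Make the cyclic base change of degree $3$ branched at $\lambda=0$ and at two general points. The new base is an elliptic curve. Let $X$ be the relatively minimal model of the pullback, and let $\tau$ generate the covering group. Near $\lambda=0$, put $\lambda=w^3$, $x=w^2x'$ and $y=w^3y'$. Then $X$ is given by
$$y'^2+w^2x'y'+h(w^3)y'=x'^3,\qquad \tau(w,x',y')=(\omega w,\omega x',y').$$
So the fiber at $w=0$ is smooth, $X$ has Euler number $24$, and $O^2=-2$ on $X$.

Let $g$ be the composition of $\tau$ with translation by $P$. It has order $3$ and cyclically permutes the disjoint sections $O,P,2P$. It acts freely on the fibers over the two general branch points. On the fiber at $w=0$ it has three fixed points, each of type $\frac13(1,1)$. On the minimal resolution of $X/\langle g\rangle$, the fiber at $\lambda=0$ is $3C+E_1+E_2+E_3$, where the $E_i$ are exceptional curves of square $-3$ and $C$ is a $(-1)$-curve. The image of $O$ is a smooth elliptic curve of square $-2$, which meets $C$ once and transversally.

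Contract $C$ to obtain $V$, and let $D$ be the image of $O$. Then $D^2=-1$, and $D$ is a trisection meeting every component of every fiber. The surface $V\to\PP^1$ is relatively minimal, with Euler number $12$ and two triple fibers. By Theorem~\ref{elliptic}, $\pi_1(V)\cong\Z/3\Z$, $\chi(\cO_V)=1$ and $K_V\equiv F/3$. Properties (i)--(iii) follow.
\end{proof}

\begin{theorem}\label{kynev}
Let $Y$ be a very general surface of general type with $K_Y^2=p_g=1$, and let $K$ be its associated $K3$ surface. If $k[\phi]$ is algebraic, then $6\mid k$. Hence $Z^4(K\times Y)$ surjects onto $\Z/6\Z$.
\end{theorem}
\begin{proof}
By Lemma~\ref{cyclic}, it is again enough to verify the hypothesis of Corollary~\ref{global} for $\ell=2,3$. Let $(V,D)$ be as in Lemma~\ref{pairs}. By abundance for log canonical surfaces, a multiple of $K_V+D$ defines a birational morphism $V\to\overline V$ which contracts only $D$. Thus $\overline V$ is a Gorenstein stable surface with $K^2=1$, whose only singular point $p$ is simple elliptic of degree $1$ or $2$. We have $q(\overline V)=0$ and $\chi(\cO_{\overline V})=\chi(\cO_V)+1=2$. By Theorem~\ref{FPRthm}, $\overline V$ is defined by two sextics $F_0,G_0$ in $\PP(1,2,2,3,3)$.

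Given $U$, join $(F_0,G_0)$ by a line, with parameter $t$, to a general point $(F_1,G_1)\in U$. The Jacobian matrix of $(F_0,G_0)$ has rank one at $p$, and the sextics have no base points. Hence the total space of this family is smooth at $p$. By \cite{Sa}, there are local coordinates $x,y,z$ on the total space in which $t=f(x,y,z)$ is weighted homogeneous. It has degree $d=4$ for the weights $(1,1,2)$ if $D^2=-2$, and degree $d=6$ for the weights $(1,2,3)$ if $D^2=-1$.

We now perform the usual semistable reduction (see \cite[Appendix A]{FG} for a general account). After the base change $t=s^d$, the only singularity of the total space is $s^d=f(x,y,z)$. This is the cone over a smooth del Pezzo surface $V_2$ in $\PP(1,1,1,2)$ or $\PP(1,1,2,3)$, and $V_2$ misses the singular points of the ambient space. The weighted blowup of the vertex is therefore smooth. Its central fiber is the reduced union of $V_1=V$ and $V_2$, meeting transversally along $D$. This is a two-component degeneration with $H_1(V_1)\cong\Z/\ell\Z$.
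\end{proof}

\subsection{Some remaining questions}
\begin{enumerate}
\item Does the integral Hodge conjecture hold for a product of two $K3$ surfaces? By Lemma~\ref{k3}, the obstruction used here vanishes in that case.
\item The surfaces in Theorem~\ref{main} are very general members of their families. Are there examples defined over a number field?
\end{enumerate}

\end{document}
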